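\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\var}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}
{\large\textbf{Anomalous Semiclassical Limits of Wigner Functions\\ for the Hartree Dynamics}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}
\begin{center}\textbf{Abstract}\end{center}

{\footnotesize
We study the semiclassical limit of the three-dimensional Hartree equation with Coulomb or Newton interaction. For mixed states whose Wigner functions are bounded in $L^2$, the limit is known to solve the Vlasov--Poisson equation. We prove that this is false for pure states. It fails even when the initial Wigner functions converge to a smooth compactly supported function, the initial densities are bounded in every $L^p$, $p<\infty$, and the kinetic and potential energies converge.

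The limit can follow a classical solution for a while and then undergo any small prescribed redistribution of velocities that preserves the local mass, momentum and energy. For mixed states, the same construction shows that the $L^2$ bound cannot be relaxed by any divergent factor.

The proof realizes the redistribution by many light bunches of particles that focus simultaneously, and then passes from classical solutions to wave functions by superposing coherent states.
}

\tableofcontents

\section{Introduction}

\subsection{Formulations of the problem}

A pure state in a self-consistent Coulomb field is a wave function $u^\var$ of norm one in $L^2(\R^3)$ solving the Hartree, or Schr\"odinger--Poisson, equation
\begin{equation}\label{SP}
i\var\pa_tu^\var=-\frac{\var^2}{2}\Delta u^\var+\kappa\,(\phi*|u^\var|^2)\,u^\var,\qquad \phi(x)=\frac1{4\pi|x|}.
\end{equation}
Here $\var$ is the Planck constant, and $\kappa=1$ (repulsion) or $\kappa=-1$ (attraction). A mixed state is a nonnegative operator $A^\var$ of trace one solving
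\begin{equation}\label{H}
i\var\pa_tA^\var=\Big[-\frac{\var^2}2\Delta+\kappa\,\phi*\rho^\var,A^\var\Big],\qquad \rho^\var(x)=A^\var(x,x).
\end{equation}
The Wigner function of a pure state is
\[
W^\var[u](x,v)=\frac1{(2\pi)^3}\int e^{iy\cdot v}\,u\Big(x-\frac{\var y}2\Big)\,\overline u\Big(x+\frac{\var y}2\Big)\,dy,
\]
and the definition extends linearly to mixed states. Formally, its limit as $\var\to0$ solves the Vlasov--Poisson equation
\begin{equation}\label{VP}
\pa_tf+v\cdot\nabla_xf+E_f\cdot\nabla_vf=0,\qquad E_f=\kappa K*\rho_f,\qquad \rho_f=\int f\,dv,
\end{equation}
where $K(x)=x/(4\pi|x|^3)$. We ask whether this formal limit is correct for pure states whose initial data converge to a smooth function with no concentration of mass or energy. We show that it is not. The precise statement is in Section \ref{sec:main}.

\subsection{Physical context}

For mixed states the limit is well understood. Lions and Paul \cite{LPa} and Markowich and Mauser \cite{MM} proved that limit points are weak solutions of \eqref{VP} when the energy is bounded and the Wigner functions are bounded in $L^2$. Athanassoulis, Paul, Pezzotti and Pulvirenti \cite{APPP} proved strong $L^2$ convergence with a rate for smooth interactions, and asked when and why strong convergence fails. Strong convergence is now known for the Coulomb interaction as well \cite{LS,CLS}; see \cite{Smi} for estimates uniform in time near homogeneous equilibria.

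None of these results applies to pure states, for which $\|W^\var[u]\|_{L^2}=(2\pi\var)^{-3/2}$. For smooth interactions this makes no difference to the weak limit \cite{LPa,GP1}. For the Coulomb interaction, Zhang, Zheng and Mauser \cite{ZZM} proved in dimension one that limits of pure states are weak solutions of \eqref{VP}. In dimension three the limit has been justified for monokinetic data before caustics form \cite{Z,AC,GP2}; see also \cite{BEH} for a multiphase point of view. The modulated energy arguments of \cite{Z,GP2}, like their classical counterpart \cite{Ser}, require essentially only convergence of the initial data and of their energies. As far as we know, it has remained open whether the same holds for data with a spread of velocities.

We answer this negatively for every smooth compactly supported datum. The phenomenon differs from the non-uniqueness for \eqref{VP} recently found by Huang, Wu and Xiong \cite{HWX}. In our setting there is a unique global classical solution, and the limit is not a solution at all.

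The mechanism is a scaling property of \eqref{VP}. Consider a bunch of mass $m$ and velocity spread $\theta$ that focuses into a ball of radius $\ell$. Its own field changes its velocities by a fraction of order $m/(\ell\theta^2)$ of $\theta$. Thus an arbitrarily light bunch can undergo a collision of fixed strength. If about $1/m$ bunches focus at the same instant, the macroscopic velocity distribution jumps, although the density is bounded before and after. We show that the translates, rotations and dilates of one such collision generate every small conservative jump.

Several tools come from earlier work. The estimates for one bunch are a scale-invariant version of those of Bardos and Degond \cite{BD}. The decomposition of a jump is a variant of Calder\'on's reproducing formula. The quantum part uses the propagation of coherent states \cite{Hag,APPP2}. Its random sampling, and the device that reduces a logarithmic loss to its square root, follow Lazarovici and Pickl \cite{LP}.

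\subsection{Notation}

We write $\hat h(\xi)=\int e^{-i\xi\cdot x}h\,dx$ and $\la y\ra=(1+|y|^2)^{1/2}$. The H\"older seminorm of exponent $1/2$ is $[\,\cdot\,]_{1/2}$. For a function or measure $\mu$ of the velocity we put $\mu_\theta(v)=\theta^{-3}\mu(v/\theta)$. The bounded Lipschitz distance between measures is $\mathrm{dist}$.

We use the following known facts, for both signs of $\kappa$.
\begin{itemize}
\item A nonnegative datum in $C_c^\infty(\R^6)$ generates a global smooth solution of \eqref{VP}, compactly supported on bounded time intervals \cite{Pf,LPe}. We call these the \emph{classical solutions}.
\item Weakly continuous, nonnegative, finite measure solutions of \eqref{VP} with $\rho_f\in L^\infty_{t,x}$ are determined by their initial data \cite{Loe}.
\item Equation \eqref{SP}, and finite systems of the same type, are globally well posed and preserve the Schwartz class; see \cite{GV}.
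\end{itemize}

\subsection{Organization of the paper}

Section 2 states the results. Section 3 shows that classical solutions are limits of pure states. Section 4 constructs an elementary collision and decomposes a jump into such collisions. Section 5 studies a lattice of colliding bunches, and Section 6 completes the proofs. The Appendix constructs the points used in Section 3.

\section{The main result}\label{sec:main}

\subsection{Statement of the result}

Let $f_0\in C_c^\infty(\R^6)$ be a probability density. A family of Schwartz functions $u_0^\var$ of norm one is \emph{well prepared for $f_0$} if, as $\var\to0$,
\begin{gather*}
W^\var[u^\var_0]\to f_0\ \text{ in }\mathcal D',\qquad \|\var\nabla u_0^\var\|_{L^2}^2\to\int|v|^2f_0,\\
\limsup\big\||u_0^\var|^2\big\|_{L^p}<\infty\quad\text{for all }p<\infty .
\end{gather*}
The densities then converge weakly to $\rho_{f_0}$. Hence the force fields converge in $L^2\cap L^\infty$, and the potential energies converge too.

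Let $f_-\in C_c^\infty(\R^6)$ be a probability density. We call $Q$ a \emph{conservative jump for $f_-$} if there are an open set $\Omega\subset\R^3$ and an open ball $B\subset\R^3$ such that $f_->0$ on $\Omega\times B$, $Q\in C_c^\infty(\Omega\times B)$, and
\begin{equation}\label{cons}
\int Q(x,v)\,(1,v,|v|^2)\,dv=0\qquad\text{for all }x .
\end{equation}
For small $\delta\ge0$ we define a curve $f$ as follows. For $t<0$ it is the classical solution equal to $f_-$ at $t=0$. For $t>0$ it is the classical solution equal to $f_+=f_-+\delta Q$ at $t=0$. Thus
\begin{equation}\label{anom}
\pa_tf+v\cdot\nabla_xf+E_f\cdot\nabla_vf=\delta\,Q(x,v)\,\mathrm{Dirac}_{t=0}.
\end{equation}

\begin{teo}\label{main}
Let $\kappa=\pm1$. There is $T_0>0$, depending only on bounds for $\|f_-\|_{C^1}$ and $\supp f_-$, with the following property. For every conservative jump $Q$ there is $\delta_0>0$ such that, whenever $0\le\delta\le\delta_0$ and $0<T\le T_0$, there are solutions $u^\var$ of \eqref{SP} satisfying:
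\begin{itemize}
\item $u^\var(-T)$ is well prepared for $f(-T)$;
\item $W^\var[u^\var(t)]\to f(t)$ in $\mathcal D'(\R^6)$ as $\var\to0$, uniformly for $t$ in compact subsets of $[-T,T]\setminus\{0\}$.
\end{itemize}
\end{teo}

\begin{cor}\label{cor1}
For every probability density $f_0\in C_c^\infty(\R^6)$ and every sufficiently small $t_0>0$, there are well prepared data whose Wigner functions, evolved by \eqref{SP}, have the following behaviour. On $[0,t_0)$ they converge to the classical solution with datum $f_0$. On $(t_0,2t_0]$ they converge to a different classical solution. The limit is not a weak solution of \eqref{VP} on $(0,2t_0)$.
\end{cor}

The next statement shows that the $L^2$ hypothesis of \cite{LPa,MM} is sharp.

\begin{cor}\label{cor2}
Let $f$ and $T$ be as in Theorem \ref{main}, and let $M_\var\to\infty$ arbitrarily slowly. There are solutions of \eqref{H}, with convergent initial kinetic and potential energies, whose Wigner functions converge to $f$ as in Theorem \ref{main} and have $L^2$ norm at most $M_\var$ for small $\var$.
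\end{cor}

The anomaly is already present at the classical level.

\begin{teo}\label{classical}
Let $f$ and $T$ be as in Theorem \ref{main}. There are classical solutions $f^k$ of mass one, numbers $a_k\to0$ and a constant $C$ such that:
\begin{itemize}
\item $f^k(t)$ is supported in $\{|x|+|v|\le C\}$ for $|t|\le T$;
\item $\|\rho_{f^k}(t)\|_{L^\infty}\le C$ for $a_k\le|t|\le T$;
\item $\mathrm{dist}(f^k(t),f(t))\to0$, uniformly on compact subsets of $[-T,T]\setminus\{0\}$.
\end{itemize}
\end{teo}

\noindent{\bf Remarks:}
\begin{itemize}
\item At $t=-T$, the $f^k$ converge in every Wasserstein distance of finite order, and their fields converge in $L^2\cap L^\infty$. So no weak--strong stability estimate in these quantities can hold around a smooth solution with constants depending on that solution alone. For monokinetic solutions, the modulated energy gives such an estimate.
\item The first two conditions in \eqref{cons} are necessary whenever the kinetic and potential energies stay bounded. Indeed, the quantum density and current satisfy local conservation laws whose fluxes are controlled by these energies, so their limits cannot jump.
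\end{itemize}

\subsection{Remarks on the initial data and assumptions}

\begin{rem}\rm
The data are superpositions of coherent states, placed so that the particles focus at $t=0$. The theorem says nothing about a fixed WKB datum after its first caustic.
\end{rem}

\begin{rem}\rm
We obtain one jump, on a short time interval. The restriction on time prevents the bunches from focusing again. We do not know whether the construction can be iterated to produce a collision term that acts continuously in time.
\end{rem}

\section{The Hartree dynamics of pure states}

\begin{prop}\label{pure}
Let $f$ be a classical solution of mass one with datum $f_0$, and let $T>0$. There are solutions $u^\var$ of \eqref{SP}, well prepared for $f_0$ at $t=0$, such that $W^\var[u^\var(t)]\to f(t)$ in $\mathcal D'$ uniformly on $[0,T]$. Moreover, for small $\var$ and all integers $p\ge1$,
\begin{equation}\label{Lp}
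\big\||u^\var(0)|^2\big\|_{L^p}\le Cp\,(1+\|\rho_{f_0}\|_{L^\infty}),
\end{equation}
with $C$ an absolute constant.
\end{prop}

In this section implicit constants may depend on $f$ and $T$. Set
\[
r=\var^{1/2},\quad s=\var^{2/5},\quad\gamma=10^{-4},\quad N=\lceil\var^{-3/2-\gamma}\rceil,\quad n=100,
\]
and let $\|w\|_\Sigma=\sum_{|\alpha|+|\beta|\le n}\|y^\alpha\pa^\beta w\|_{L^2}$. Write $\rho=\rho_f$ and $V=\kappa\phi*\rho$, and let $(X,P)(t,z)$ be the flow of $f$. This flow is bi-Lipschitz, so there is $c_0>0$ such that
\begin{equation}\label{bilip}
|z-z'|\ge s\ \Longrightarrow\ |X(t,z)-X(t,z')|+|P(t,z)-P(t,z')|\ge2c_0s .
\end{equation}
Put $\lambda_0=c_0s/\var$. Let $w^0(t,y;z)$ solve
\[
i\pa_tw^0=-\tfrac12\Delta w^0+\tfrac12\,y\cdot\nabla^2V(t,X(t,z))y\;w^0,\qquad w^0(0)=\pi^{-3/4}e^{-|y|^2/2}.
\]
It is an even Gaussian in $y$ and depends smoothly on $z$. Given points $z_j$, write $X_j,P_j,w_j^0$ for the corresponding objects, and set
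\[
(\T_jw)(x)=r^{-3/2}e^{iP_j\cdot(x-X_j)/\var}\,w\big((x-X_j)/r\big).
\]
Commuting $y$ and $\nabla_y$ with a phase-space translation $n$ times gives
\begin{equation}\label{amb}
\Big|\big(\overline{\T_iw}\;\T_jw'\big)^{\wedge}(\xi)\Big|\lesssim\Big\la\frac{|X_i-X_j|+|\var\xi+P_i-P_j|}{r}\Big\ra^{-n}\|w\|_\Sigma\|w'\|_\Sigma .
\end{equation}

\begin{lemma}[Choice of the centres]\label{sample}
For small $\var$ there are $N-O(\var^{-3/4})$ points $z_j\in\supp f_0$ such that $N^{-1}\sum_j\mathrm{Dirac}_{z_j}\to f_0$ weakly and, for $t\in[0,T]$:
\begin{enumerate}
\item[(a)] $|z_i-z_j|\ge s$ for $i\ne j$;
\item[(b)] every ball of radius $R\ge r$ contains $O(NR^3)$ of the points $X_j(t)$;
\item[(c)] $\rho^0=N^{-1}\sum_j|\T_jw_j^0|^2$ satisfies
\[
r^{|\alpha|-2}\|\pa^\alpha\phi*(\rho^0-\rho)\|_{L^\infty}\lesssim\var^{\gamma/3},\qquad1\le|\alpha|\le n;
\]
\item[(d)] with $\mathcal N_\lambda=N^{-1}\sum_{i\ne j}\la(X_i-X_j)/r\ra^{-4}\,\mathbf 1_{|P_i-P_j|<4\var\lambda}$,
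\[
\int_0^T\sum_{\lambda\in\{\lambda_0,2\lambda_0,4\lambda_0,\dots\}}\lambda^{-2}\mathcal N_\lambda^{1/2}\,dt\le\var^{1.8-\gamma}.
\]
\end{enumerate}
\end{lemma}

The proof is in the Appendix. With $L=\log(1/\var)$, property (b) implies
\begin{equation}\label{count}
\sum_j\la(x-X_j)/r\ra^{-4}\lesssim Nr^3,\qquad\sum_j\la(x-X_j)/r\ra^{-3}\lesssim Nr^3L .
\end{equation}

\begin{proof}[Proof of Proposition \ref{pure}]
\emph{Step 1: the data.} Let $u=u^\var$ solve \eqref{SP} with
\[
u(0)=\sqrt m\sum_j\varsigma_j\T_jw_j^0(0),\qquad\varsigma_j=\pm1,
\]
where $m$ is chosen so that $\|u(0)\|_{L^2}=1$. By (a) and \eqref{amb}, different packets are orthogonal up to $O(\var^{10})$, and so are their images under $\var\nabla$. Hence $mN=1+O(\var^{3/4})$, and the kinetic energy converges.

By (c) with $|\alpha|=2$, we have $\rho^0\le\rho+1$. For independent random signs, Khintchine's inequality gives $\mathbb E|u(0,x)|^{2p}\le(Cp\,\rho^0(0,x))^p$. Integrating in $x$ and summing over $p$ with suitable geometric weights, we find signs for which \eqref{Lp} holds for all $p$.

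\emph{Step 2: a decomposition.} Let $\Pi$ be the Fourier projection on $|\xi|\le\lambda_*:=\var^{-1/2-\gamma}$. Given $u$, define functions $u_j$ and a potential $U$ by
\begin{gather*}
i\var\pa_tu_j=-\tfrac{\var^2}2\Delta u_j+(V+U)u_j,\qquad u_j(0)=\varsigma_j\T_jw_j^0(0),\\
V+U=\kappa\phi*\big(\Pi|u|^2+(1-\Pi)\rho_d\big),\qquad\rho_d=m\sum_j|u_j|^2 .
\end{gather*}
This is a Hartree system whose kernel differs from $\phi$ by a smooth bounded function, with a given smooth external potential. It therefore has a global Schwartz solution. Put
\[
\tilde u=\sqrt m\sum_ju_j,\qquad\chi=u-\tilde u,\qquad\rho_\times=|\tilde u|^2-\rho_d,
\]
and
\[
h=|u|^2-\rho_d=\rho_\times+2\,\mathrm{Re}(\overline{\tilde u}\chi)+|\chi|^2 .
\]
Then $\kappa\phi*|u|^2=V+U+Y$, where
\begin{equation}\label{UY}
U=\kappa\phi*(\rho_d-\rho+\Pi h),\qquad Y=\kappa\phi*(1-\Pi)h .
\end{equation}
The remainder $\chi$ solves the Schr\"odinger equation with the real potential $\kappa\phi*|u|^2$ and the source $Y\tilde u$. Thus $q(t)=\|\chi(t)\|_{L^2}$ satisfies
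\begin{equation}\label{q}
q(t)\le\var^{-1}\int_0^t\|Y\|_{L^2}\|\tilde u\|_{L^\infty}.
\end{equation}
For a suitable real $S_j(t)$ we have $u_j=\varsigma_je^{iS_j/\var}\T_jw_j$, where
\begin{equation}\label{wj}
\begin{gathered}
i\pa_tw_j=-\tfrac12\Delta w_j+V_jw_j,\\
V_j(y)=\var^{-1}\big[(V+U)(X_j+ry)-(V+U)(X_j)-ry\cdot\nabla V(X_j)\big].
\end{gathered}
\end{equation}
Let
\[
e(t)=\max_j\|w_j-w_j^0\|_\Sigma,\qquad d(t)=\max_j\Big|\int y|w_j|^2dy\Big| .
\]
These vanish at $t=0$, as does $q$. We work on an interval $[0,t_*]$ on which
\begin{equation}\label{boot}
e\le\var^{\gamma/5},\qquad q\le\var^{0.78},
\end{equation}
and improve both bounds. On this interval $d\lesssim e$ and $|w_j(y)|\lesssim\la y\ra^{-4}$. By \eqref{count},
\begin{equation}\label{sup}
|\tilde u|\le\sqrt m\sum_j|u_j|\lesssim(Nr^3)^{1/2}\lesssim\var^{-\gamma/2}.
\end{equation}

\emph{Step 3: the interference terms.} For $|\xi|<\lambda_0$, estimates \eqref{bilip} and \eqref{amb} give
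\begin{equation}\label{low}
|\hat\rho_\times(\xi)|\lesssim N(s/r)^{-n}\lesssim\var^8 .
\end{equation}
Now consider a shell $\lambda\le|\xi|<2\lambda$ with $\lambda=2^l\lambda_0$. By \eqref{amb}, the pairs with $|P_i-P_j|\ge4\var\lambda$ contribute $O(N(r\lambda)^{-n})$ to $\hat\rho_\times$. The sum over the other pairs is bounded pointwise in $x$ by
\[
G_\lambda=m\sum_{i\ne j}|u_i||u_j|\,\mathbf 1_{|P_i-P_j|<4\var\lambda}.
\]
We have $\|G_\lambda\|_{L^\infty}\lesssim\var^{-\gamma}$ by \eqref{sup}, and $\|G_\lambda\|_{L^1}\lesssim\mathcal N_\lambda$. Plancherel's theorem, \eqref{low} and (d) now yield
\begin{equation}\label{cross}
\int_0^{t_*}\|\phi*(1-\Pi)\rho_\times\|_{L^2}\,dt\lesssim\var^{1.8-3\gamma/2}.
\end{equation}

\emph{Step 4: the remainder.} From \eqref{UY} and \eqref{sup},
\[
\|Y\|_{L^2}\lesssim\|\phi*(1-\Pi)\rho_\times\|_{L^2}+\lambda_*^{-2}\var^{-\gamma/2}q+\lambda_*^{-1/2}q^2 .
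\]
Inserting this and \eqref{cross} in \eqref{q}, we get
\[
q(t)\lesssim\var^{0.8-2\gamma}+\int_0^t\big(\var^\gamma+\var^{-3/4}q\big)\,q .
\]
By \eqref{boot} and Gronwall's lemma, $q\lesssim\var^{0.8-2\gamma}$. This improves the second bound in \eqref{boot}.

\emph{Step 5: the packets.} We claim that
\begin{equation}\label{U}
\mathcal U:=\sum_{1\le|\alpha|\le n}r^{|\alpha|-2}\|\pa^\alpha U\|_{L^\infty}\lesssim Ld+e+\var^{\gamma/3}.
\end{equation}
Write $\rho_d-\rho=(\rho_d-mN\rho^0)+(mN\rho^0-\rho)$. The second term contributes $O(\var^{\gamma/3})$, by (c) and Step 1. By \eqref{low} and the Fourier inversion formula, $\Pi h$ contributes at most a constant times
\[
(r\lambda_*)^n\big(\lambda_*^3\var^8+\lambda_*^{3/2}\var^{-\gamma/2}q+\lambda_*^3q^2\big)\lesssim\var^{0.01}.
\]

For the first term let $b_j=|w_j|^2-|w_j^0|^2$. It has zero integral, and its first moment is at most $d$ in size. Moreover $\|\la y\ra^{10}\pa^\beta b_j\|_{L^6}\lesssim e$ for $|\beta|\le n-1$. Indeed, in each product one factor has at most $n/2$ derivatives and is bounded with this weight, while the other is bounded in $H^1\subset L^6$. For $\beta\ne0$, the integral and the first moment of $\pa^\beta b_j$ both vanish. Expanding $K(y-y')$ to first order in the region $|y'|\le|y|/2$, and using H\"older's inequality elsewhere, we obtain
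\[
|K*\pa^\beta b_j(y)|\lesssim d\,\la y\ra^{-3}+e\,\la y\ra^{-4}.
\]
The contribution of $\rho_d-mN\rho^0$ to $\mathcal U$ is bounded by $mr^{-3}$ times the sum over $j$ of these quantities at $y=(x-X_j)/r$. By \eqref{count} it is $O(Ld+e)$. This proves \eqref{U}.

In particular $\mathcal U\lesssim1$. So $|\nabla V_j|\lesssim\la y\ra$, and the derivatives of $V_j$ of orders $2,\dots,n$ are bounded. Commuting $y^\alpha\pa^\beta$ with \eqref{wj} shows that its propagator is uniformly bounded in $\Sigma$. The difference $w_j-w_j^0$ solves \eqref{wj} with the source
\[
\big(V_j-\tfrac12\,y\cdot\nabla^2V(X_j)y\big)w_j^0,
\]
whose $\Sigma$ norm is $O(\mathcal U+r)$. Also,
\[
\frac d{dt}\int y|w_j|^2=\mathrm{Im}\int\overline{w_j}\,\nabla w_j=O(e),
\]
because $w_j^0$ is even. Therefore
\[
e(t)\lesssim\int_0^t\big(Ld+e+\var^{\gamma/3}\big),\qquad d(t)\lesssim\int_0^te .
\]
Gronwall's lemma applied to $e+\sqrt L\,d$ gives $e\lesssim\var^{\gamma/3}\exp(C\sqrt L)$. This improves the first bound in \eqref{boot}. By continuity, \eqref{boot} holds on $[0,T]$.

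\emph{Step 6: the limit.} Let $a\in C_c^\infty(\R^6)$, and let $a^w$ be its Weyl quantization, so that $\int a\,W^\var[u]=\la u,a^wu\ra$. Since $q\to0$, we may replace $u$ by $\tilde u$. The operators $\T_j^{-1}a^w\T_j$ are uniformly bounded in $\Sigma$, and they differ from $a(X_j,P_j)$ by $O(r)$ as maps from $\Sigma$ to $L^2$. By \eqref{bilip} and \eqref{amb}, the terms with $i\neq j$ are negligible. Hence
\[
\int a\,W^\var[u(t)]=m\sum_ja(X_j(t),P_j(t))+o(1)\longrightarrow\int a\,f(t),
\]
uniformly on $[0,T]$.
\end{proof}

\section{Elementary collisions}

From now on the analysis is classical. The map $(t,x,v)\mapsto(-t,-x,v)$ preserves \eqref{VP}, so estimates for positive times also hold for negative times.

Let $\mathcal B$ be the open unit ball of $\R^6$. A \emph{profile} is a function $0\le F\in C_c^\infty(\mathcal B)$ with $\|F\|_{L^\infty}+\|\nabla F\|_{L^\infty}\le1$. A \emph{cell} is a datum of the form
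\begin{equation}\label{cell}
g_0(x,v)=\frac m{(\ell\theta)^3}\,F\Big(\frac{x-x_0}\ell,\frac{v-w}\theta\Big),
\end{equation}
and its \emph{coupling} is $\eta=m/(\ell\theta^2)$.

Let $g$ be the transport of $g_0$ by a smooth field $E=E_g+E^{\rm ext}$. Let $c(t)$ be the characteristic starting from $(x_0,w)$, and put $\sigma(t)=\ell+\theta t$. Define
\[
\Gamma(t)=\sup|\nabla E^{\rm ext}|+\sigma^{1/2}[\nabla E^{\rm ext}]_{1/2},
\]
where both terms are taken on the ball $B(c(t),2\sigma(t))$.

\begin{lemma}[Dispersion of a cell]\label{disp}
There are absolute constants $\eta_*,C>0$ such that, if
\[
\eta+\int_0^{t_*}\Gamma\,\frac\sigma\theta\,dt\le\eta_*,
\]
then for $0\le t\le t_*$ we have $\supp g(t)\subset B(c,2\sigma)\times B(\dot c,2\theta)$ and
\begin{equation}\label{decay}
\|\rho_g\|_{L^\infty}+\sigma^{1/2}[\rho_g]_{1/2}\le Cm\sigma^{-3},\qquad\|E_g\|_{L^\infty}\le Cm\sigma^{-2}.
\end{equation}
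In particular $\int_t^{t_*}\|E_g\|_{L^\infty}\le C\eta\theta\ell/\sigma(t)$. We may assume $C\eta_*\le1/4$.
\end{lemma}

\begin{proof}
For $(y,p)\in\mathcal B$, let $c(t)+\Xi_t(y,p)$ be the characteristic starting from $(x_0+\ell y,w+\theta p)$. Suppose that on some interval
\begin{equation}\label{boot2}
\|\Xi_t-(\ell y+\theta tp)\|_{C^{1,1/2}(\mathcal B)}\le\sigma/10^2 .
\end{equation}
Then $|\Xi_t|\le2\sigma$. Consider $\Psi=\sigma^{-1}(\Xi_t,\ \theta ty-\ell p)$. It is a small $C^{1,1/2}$ perturbation of an orthogonal map of $\R^6$ multiplied by a number in $[2^{-1/2},1]$. Since $\mathcal B$ is convex, $\Psi$ is bi-Lipschitz.

The image of $F\,dy\,dp$ under $\Psi$ therefore has a density of bounded $C^{1/2}$ norm, supported in a fixed ball. Integrating out the last three variables gives the bounds on $\rho_g$ in \eqref{decay}. The Schauder estimate gives the bound on $E_g$, and also
\[
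\|\nabla E_g\|_{L^\infty}+\sigma^{1/2}[\nabla E_g]_{1/2}\lesssim m\sigma^{-3}.
\]

Since $\ddot\Xi=E(c+\Xi)-E(c)$, it follows that $\|\ddot\Xi\|_{C^{1,1/2}}\lesssim m\sigma^{-2}+\Gamma\sigma$. Now $\int_0^\infty m\sigma^{-2}dt=\eta\theta$, so
\[
\|\dot\Xi_t-\theta p\|_{C^{1,1/2}}\lesssim\eta_*\theta .
\]
For small $\eta_*$ this bounds the velocities and, after one more integration, improves \eqref{boot2}. The lemma follows by continuity.
\end{proof}

Take $E^{\rm ext}=0$ and $\eta\le\eta_*$. Then
\[
g(t,x,v)=\frac m{(\ell\theta)^3}\,G\Big(\frac{\theta t}\ell,\frac{x-x_0-wt}\ell,\frac{v-w}\theta\Big),
\]
where $\eta G$ is the classical solution with datum $\eta F$. By \eqref{decay}, the velocity of each characteristic of $\eta G$ converges at the rate $1/|t|$ as $t\to\pm\infty$. So the velocity marginal of $G$ converges to measures $\mu_\pm$ supported in $B(0,3)$. That of $g$ converges to $m(\mu_\pm)_\theta(v-w)$.

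Replacing $F(y,p)$ by $F(-y,p)$ exchanges $\mu_+$ and $\mu_-$. Rotating $F$ in both variables rotates $\mu_\pm$.

\begin{lemma}[A nontrivial collision]\label{coll}
There are a profile $F$ and $\eta\in(0,\eta_*/2]$ such that $\mu=\mu_+-\mu_-$ satisfies
\[
\int(1,v,|v|^2)\,d\mu=0,\qquad M:=\int v\otimes v\,d\mu\neq0 .
\]
\end{lemma}

\begin{proof}
Mass, momentum and energy are conserved, and the potential energy is $O(1/|t|)$ by \eqref{decay}. This gives the first assertion.

Next,
\[
M_{11}=2\eta\kappa\int_\R\int v_1\,(K_1*\rho_G)\,G\,dx\,dv\,dt,
\]
and the inner integral is $O(\la t\ra^{-2})$ uniformly in $\eta$. As $\eta\to0$, $G$ converges weakly to the free evolution of $F$, and $K*\rho_G$ converges uniformly for each $t$. We use the identity
\[
\int_\R K(b+tu)\,dt=\frac{b^\perp}{2\pi|u||b^\perp|^2},
\]
where $b^\perp$ is the component of $b$ orthogonal to $u$. Dominated convergence and the oddness of $K$ give
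\[
\lim_{\eta\to0}\frac{M_{11}}\eta=\frac\kappa{2\pi}\int\frac{u_1\,b_1^\perp}{|u||b^\perp|^2}\,F(y,p)F(y',p')\,dy\,dp\,dy'dp',
\]
with $b=y-y'$ and $u=p-p'$. The integral converges absolutely.

Take $F$ to be a small multiple of $\sum_\pm\zeta(y\mp b_0)\zeta(p\mp u_0)$, where $\zeta\geq 0$ is a narrow bump, $b_0=(1,1,0)/4$ and $u_0=(1,-1,0)/4$. The two diagonal terms vanish, because the kernel is odd in $b$ and the law of $b$ is even and independent of $u$. In the two cross terms $(b,u)$ is close to $\pm2(b_0,u_0)$, where the kernel is positive. So the limit is nonzero, and any small $\eta$ will do.
\end{proof}

We fix this $\eta$ for the rest of the paper. A profile is \emph{active} if it is obtained from this $F$ by a rotation, possibly followed by $y\mapsto-y$. In the next lemma, convolutions are in $v$.

\begin{lemma}[Decomposition of a jump]\label{dec}
Let $Q\in C_c^\infty(\Omega\times B)$ satisfy \eqref{cons}. There are numbers $\theta_l\in(0,1]$, active profiles $F_l$ with asymptotic measures $\mu_\pm^l$, and functions $0\le c_l\in C_c^\infty(\Omega\times B)$, $l\ge1$, such that
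\[
Q=\sum_lc_l*(\mu_+^l-\mu_-^l)_{\theta_l},\qquad\sum_l\theta_l^{-4}\|c_l\|_{C^1}<\infty .
\]
All the functions $c_l$ and $c_l*(\mu^l_\pm)_{\theta_l}$ are supported in one compact subset of $\Omega\times B$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the space of symmetric traceless $3\times3$ matrices, and put $\mathcal DS=\sum_{a,b}\pa_{v_a}\pa_{v_b}S_{ab}$.

We first write $Q=\mathcal DS$ with $S\in C_c^\infty(\Omega\times B;\mathcal S)$. A function in $C_c^\infty(\Omega\times B)$ with zero integral in $v$ is the $v$-divergence of a vector field in the same class \cite{Bog}. Applying this twice, with the first two conditions in \eqref{cons}, gives $Q=\mathcal DS'$ with $S'$ symmetric. The third condition says that $\int\mathrm{tr}\,S'dv=0$, so $\mathrm{tr}\,S'=3\dv b$ for some $b$. Then
\[
S=S'-\tfrac32(\dv b)I+\tfrac34(\nabla b+\nabla b^T)
\]
is traceless, and $\mathcal DS=Q$.

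Fix $\psi\in C_c^\infty(\R^3)$ with integral one. By Lemma \ref{coll} and the same argument, $\mu*\psi=\mathcal D\tau$ for some $\tau\in C_c^\infty(\R^3;\mathcal S)$. Taking second moments gives $\int\tau=M/2\ne0$.

The rotation group acts irreducibly on $\mathcal S$. So there are five rotated copies $\mu^k$ of $\mu$, with $\mu^k*\psi=\mathcal D\tau^k$, such that the matrices $\int\tau^k$ form a basis of $\mathcal S$. Let $S^k$ denote coordinates in this basis, and put
\[
\mathcal P_\theta S=\sum_{k=1}^5S^k*\tau^k_\theta .
\]
This is an approximate identity. There is $C_1$ such that, for all $\theta$ and $j$,
\[
\|(1-\mathcal P_\theta)S\|_{C^j}\le C_1\min\big(\|S\|_{C^j},\ \theta\|S\|_{C^{j+1}}\big).
\]

Let $\vartheta_i=2^{-i}\vartheta_0$, $S_0=S$ and $S_{i+1}=(1-\mathcal P_{\vartheta_i})S_i$. Using the second bound in the last $\nu$ steps and the first bound in the others gives $\|S_i\|_{C^1}\lesssim_\nu C_1^i\vartheta_i^\nu$. For large $\nu$ this is $O(\vartheta_i^7)$. Hence $S=\sum_i\mathcal P_{\vartheta_i}S_i$, and
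\[
Q=\sum_{i,k}c_{ik}*\mu^k_{\vartheta_i},\qquad c_{ik}=\vartheta_i^{-2}S_i^k*\psi_{\vartheta_i},\qquad\|c_{ik}\|_{C^1}\lesssim\vartheta_i^5 .
\]
All supports lie within distance $O(\vartheta_0)$ of $\supp S$, and we take $\vartheta_0$ small.

Finally, choose a cutoff $0\le\zeta\in C_c^\infty(\Omega\times B)$ equal to one near $\supp S$, and write
\[
c_{ik}=c^+_{ik}-c^-_{ik},\qquad c_{ik}^\pm=\|c_{ik}\|_{L^\infty}\zeta\pm c_{ik}/2\ge0 .
\]
The minus sign is absorbed by reflecting the profile, which changes $\mu^k$ into $-\mu^k$.
\end{proof}

\section{Vlasov evolution of a lattice of cells}

Fix $R,A\ge1$. A \emph{configuration} consists of the following data.
\begin{itemize}
\item A background $0\le g\in C_c^\infty(\R^6)$, supported in $\{|x|,|v|\le R\}$, with $\|g\|_{C^1}\le A$.
\item Finitely many \emph{types} $\iota$. Each has an active profile $F_\iota$, a velocity $|w_\iota|\le R$, a scale $\theta_\iota\in(0,1]$, and a continuous density $c_\iota(x)\ge0$ supported in $\{|x|\le R\}$. We require
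\begin{equation}\label{small}
\sum_\iota\theta_\iota^{-4}\|c_\iota\|_{L^\infty}\le1 .
\end{equation}
\end{itemize}
Its incoming and outgoing states are the measures
\[
\nu_\pm=g+\sum_\iota c_\iota(x)\,(\mu_\pm^\iota)_{\theta_\iota}(v-w_\iota).
\]

\begin{prop}\label{lattice}
There are $T_0,C>0$, depending only on $R$ and $A$, with the following property. For every configuration there are classical solutions $f^a$, defined for small $a>0$, such that:
\begin{enumerate}
\item[(i)] $f^a(t)$ is supported in $\{|x|+|v|\le C\}$ for $|t|\le T_0$;
\item[(ii)] $\|\rho_{f^a}(t)\|_{L^\infty}\le C$ for $a\le|t|\le T_0$;
\item[(iii)] $\mathrm{dist}(f^a(t),\nu_\pm)\le C|t|^{1/2}+o(1)$ as $a\to0$, uniformly for $a\le\pm t\le T_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Constants $C$ depend only on $R$ and $A$. Constants $C'$ may depend on the configuration, but not on $a$. We consider $0\le t\le T_0\le1$.

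\emph{Step 1: the datum.} Choose distinct nonzero points $e_\iota\in[0,1)^3$. At each site $x_j\in a(\mathbb Z^3+e_\iota)$ where $c_\iota>0$, place a cell \eqref{cell} with profile $F_\iota$ and parameters
\[
w_j=w_\iota,\qquad\theta_j=\theta_\iota,\qquad m_j=a^3c_\iota(x_j),\qquad\ell_j=m_j/(\eta\theta_\iota^2)\le C'a^3 .
\]
Its coupling is $\eta$. At each site $x_j\in a\mathbb Z^3$ with $|x_j|\le R$, place
\[
a^{-3}\zeta\big((x-x_j)/a^2\big)\,g(x_j,v),
\]
where $0\le\zeta\in C_c^\infty(B(0,1/2))$ has integral one. This is a cell with $w_j=0$, $\theta_j=2R$, $\ell_j=a^2$ and $m_j=Ca^3$, so its coupling is $O(a)$. We regard these passive cells as one more type.

Let $f^a$ be the classical solution whose datum is the sum of all the cells. Write $f^a=\sum_jf_j$, where $f_j$ is the transport of the $j$-th cell. The external field $E_j^{\rm ext}$ acting on it is the field of all the other cells.

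\emph{Step 2: uniform bounds.} Let $[0,t_*]\subset[0,T_0]$ be an interval on which, for every $j$,
\begin{equation}\label{boot3}
|\dot c_j|\le2R,\qquad\int_0^t\Gamma_j\,\frac{\sigma_j}{\theta_j}\le\frac{\eta_*}2 .
\end{equation}
Lemma \ref{disp} then applies to every cell. In particular,
\[
\supp\rho_{f_j}(t)\subset B(c_j,2\sigma_j)\subset B_j(t):=B(x_j,2\ell_j+6Rt).
\]

Choose $c_*\in(0,1)$, depending on the configuration, so that distinct sites are at distance at least $20Rc_*a$. For $t\le c_*a$ the balls $B_j(t)$ are at distance at least $c_*a$ from one another. Summing the Coulomb kernel and its derivatives over the lattices gives
\[
|E_j^{\rm ext}|+\Gamma_j\le C'\log(1/a)\qquad\text{on }B_j(t).
\]

For $t\ge c_*a$, any point belongs to at most $C(1+t/a)^3$ balls of each type, and $\sigma_j\ge\theta_jt$. By \eqref{decay} and \eqref{small}, the density $\rho$ of any collection of cells satisfies
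\begin{equation}\label{rho}
\|\rho\|_{L^\infty}+t^{1/2}[\rho]_{1/2}\le C(1+a/t)^3 .
\end{equation}
It is supported in a fixed ball, so the Schauder estimate applies to its field.

Combining the two ranges of time, we obtain on $B_j(t)$
\begin{equation}\label{ext}
|E_j^{\rm ext}|+\Gamma_j\le Ct^{-1/2}+C'a^{-1/2}\,\mathbf 1_{t\le a}.
\end{equation}
The integral of the right side over $[0,t]$ is at most $Ct^{1/2}+C'a^{1/2}$. Moreover $\sigma_j/\theta_j\le t+C'a^2$, and the field of a cell changes its own velocities by at most $1/4$. So both inequalities in \eqref{boot3} improve strictly if first $T_0$, and then $a$, are small. By continuity $t_*=T_0$. This proves (i), and \eqref{rho} gives (ii).

\emph{Step 3: the outgoing state.} Fix a large $S$. Consider an active cell in its own variables
\[
\Big(\frac{\theta_jt}{\ell_j},\ \frac{x-x_j-w_jt}{\ell_j},\ \frac{v-w_j}{\theta_j}\Big),
\]
up to the rescaled time $S$. By \eqref{ext}, the rescaled external field is at most $C'\ell_ja^{-1/2}$, which tends to zero. By Lemma \ref{disp}, the rescaled density and support are uniformly bounded.

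Along any sequence $a\to0$, and for any choice of sites of type $\iota$, the rescaled cells are therefore weakly compact and their fields are uniformly compact. After multiplication by $\eta$, every limit solves \eqref{VP} with datum $\eta F_\iota$ and has bounded density. By \cite{Loe} it is the classical solution. Hence, at time $t_j=S\ell_j/\theta_j$, the rescaled velocity marginal is within $C/S+o(1)$ of $\mu_+^\iota$, uniformly in $j$.

For small $a$ we have $t_j<a$. Between $t_j$ and $t\ge a$, Lemma \ref{disp} and \eqref{ext} show that velocities change by at most
\[
C/S+Ct^{1/2}+C'a^{1/2}.
\]
In a passive cell, the total change of velocity since time zero is at most $Ct^{1/2}+C'a^{1/2}$. In all cells, positions stay within $Ct+o(1)$ of $x_j$. The sum over sites is a Riemann sum for $\nu_+$, so
\[
\mathrm{dist}(f^a(t),\nu_+)\le Ct^{1/2}+C/S+o(1).
\]
Since $S$ is arbitrary, (iii) follows.
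\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{classical}]
Choose $R\ge1$ with $\supp f_-\subset\{|x|,|v|\le R\}$, and put $A=\|f_-\|_{C^1}+1$. Let $T_0$ be given by Proposition \ref{lattice}. Apply Lemma \ref{dec} to $Q$, and set
\[
G_\pm^k=\delta\sum_{l\le k}c_l*(\mu_\pm^l)_{\theta_l},\qquad g^k=f_--G_-^k .
\]
The $G^k_\pm$ are smooth, are $O(\delta)$ in $C^1$ uniformly in $k$, and are supported in a fixed compact set on which $f_->0$. So for small $\delta$ we have $g^k\ge0$ and $\|g^k\|_{C^1}\le A$. Also,
\[
g^k+G^k_-=f_-,\qquad g^k+G_+^k\to f_-+\delta Q=f_+ .
\]

Replace each convolution in $G_\pm^k$ by a Riemann sum over $w\in h\mathbb Z^3$, with $h\le1$. Together with the background $g^k$, this defines a configuration whose types are the pairs $(l,w)$, with densities $\delta h^3c_l(\cdot,w)$. The left side of \eqref{small} is at most
\[
C\delta R^3\sum_l\theta_l^{-4}\|c_l\|_{L^\infty},
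\]
so \eqref{small} holds for small $\delta$, uniformly in $k$ and $h$. Taking $h=h_k$ small, we obtain configurations with $\nu_\pm^k\to f_\pm$.

Let $f^k$ be the solution given by Proposition \ref{lattice}, with $a=a_k\to0$ so small that the term $o(1)$ in (iii) is at most $1/k$. The masses of the $f^k$ tend to one. We make them equal to one by the symmetry
\[
f(t,x,v)\mapsto\Lambda^{-3}f(t,x/\Lambda,v/\Lambda),\qquad\Lambda\to1 .
\]
The bounds on the support and the density follow from (i) and (ii).

For $|t|\ge a_k$ the fields are uniformly bounded, so the $f^k$ are equi-Lipschitz in time for the distance $\mathrm{dist}$. Along a subsequence they converge, locally uniformly for $t\ne0$. The fields converge uniformly in $x$ for each such $t$, because the densities are bounded and have a common compact support.

The limit is thus a measure solution of \eqref{VP} with bounded density on $[-T,0)$ and on $(0,T]$. By (iii), its traces at $0^\pm$ are $f_\pm$. By \cite{Loe} it equals $f$. In particular the whole sequence converges.
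\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{pure} to each $f^k$ on $[-T,T]$. This gives solutions $u^{\var,k}$ whose Wigner functions converge to $f^k$ as $\var\to0$.

The densities $\rho_{f^k}(-T)$ are uniformly bounded, so the bound \eqref{Lp} is uniform in $k$. The supports are uniformly bounded, so the kinetic energy of $f^k(-T)$ converges to that of $f(-T)$.

Fix a countable dense family of test functions. Choose $\var_k\downarrow0$ such that, for $\var\le\var_k$, the following hold:
\begin{itemize}
\item the bound \eqref{Lp} is valid for $u^{\var,k}(-T)$;
\item the initial kinetic energies of $u^{\var,k}$ and $f^k$ differ by at most $1/k$;
\item on the first $k$ test functions, $W^\var[u^{\var,k}(t)]-f^k(t)$ is at most $1/k$ for all $|t|\le T$.
\end{itemize}
Put $u^\var=u^{\var,k}$ for $\var_{k+1}<\var\le\var_k$. Wigner functions of normalized states are uniformly bounded in $\mathcal D'$, so the conclusion follows from Theorem \ref{classical}.
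\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $f_-$ be the value at time $t_0\le1$ of the classical solution with datum $f_0$. Its $C^1$ norm and support are bounded independently of $t_0$, so $t_0\le T_0$ when $t_0$ is small. Apply Theorem \ref{main} with $T=t_0$, any nonzero conservative jump and a small $\delta>0$, and translate time. By \eqref{anom}, the limit is not a weak solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
We use \cite[Theorem 1.1]{LS}. It states that if $B^\var(t)$ is the operator whose Wigner function is a given classical solution, then every solution $A^\var$ of \eqref{H} satisfies
\[
\mathrm{Tr}\,|A^\var(t)-B^\var(t)|\le C\big(\mathrm{Tr}\,|A^\var(-T)-B^\var(-T)|+\var\big),\qquad|t|\le T,
\]
where $C$ depends only on $T$ and on the classical solution.

Take the classical solution $f^k$, and let $A^{\var,k}(-T)$ be the mixture of coherent states with weight $f^k(-T)$. Its Wigner function is the convolution of $f^k(-T)$ with a Gaussian of variance $\var/2$. This differs from $f^k(-T)$ by $O(\var)$ in the Schwartz class, so the initial trace distance is $O(\var)$. Hence the Wigner functions converge to $f^k$ uniformly in time.

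Their $L^2$ norm is conserved and is at most $\|f^k\|_{L^2}$. The initial densities are uniformly bounded, and the initial energies converge. We conclude by the same diagonal argument, choosing $\var_k$ so that in addition $M_\var\ge\|f^k\|_{L^2}$ for $\var\le\var_k$.
\end{proof}

\appendix
\section{Existence of the centres: proof of Lemma \ref{sample}}

Draw $z_1,\dots,z_N$ independently with law $f_0$. Then $(X_j,P_j)(t)$ has the bounded, compactly supported law $f(t)$. We show that all the required properties hold with probability tending to one. We first treat the full sample, and then discard some points. The convergence of the empirical measure is the law of large numbers.

\emph{Property (b).} The number of $X_j(t)$ in a ball of radius $R\ge r$ has mean $O(NR^3)$, and $NR^3\ge\var^{-\gamma}$. Chernoff's inequality and a union bound over a grid of times, centres and dyadic radii give (b).

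\emph{Property (d).} We have $\mathbb E\mathcal N_\lambda\lesssim Nr^3(\var\lambda)^3$. By Jensen's inequality, the expectation of the left side of (d) is at most
\[
C\var^{3/2-\gamma/2}\lambda_0^{-1/2}\lesssim\var^{1.8-\gamma/2}.
\]
Markov's inequality gives (d).

\emph{Property (c).} Changing variables,
\[
\mathbb E\rho^0(t,x)=\int f(t,x-ry,v)\,\big|w^0\big(t,y;(X,P)(t,\cdot)^{-1}(x-ry,v)\big)\big|^2\,dy\,dv .
\]
Expand in $ry$. The first-order term vanishes because $|w^0|^2$ is even in $y$. So $\mathbb E\rho^0-\rho=O(\var)$ in $L^1\cap L^\infty$, together with all its derivatives.

Next, $r^{|\alpha|-2}\pa^\alpha\phi*\rho^0(x)$ is a sum of $N$ independent terms, each bounded by
\begin{equation}\label{term}
CN^{-1}r^{-3}\la(x-X_j)/r\ra^{-2}.
\end{equation}
Each term is $O(\var^\gamma)$, and the sum of the variances is $O((Nr^3)^{-1})=O(\var^\gamma)$. By Bernstein's inequality, a deviation larger than $\var^{\gamma/3}$ has probability at most $2\exp(-c\var^{-\gamma/3})$.

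These functions have Lipschitz constants polynomial in $1/\var$, and they are negligible for $|x|\ge\var^{-10}$. A union bound over a grid gives (c) for the full sample.

\emph{Property (a).} Discard every point that has another point at distance less than $s$. This gives (a) and preserves (b) and (d). Put $R_0=\var^{1/4}$. We claim that, at every time, every ball of radius $R_0$ contains fewer than $40$ discarded points $X_j(t)$.

Suppose not, and join points $z_i,z_j$ at distance less than $s$ by an edge. The resulting graph contains a forest with $20$ edges and no isolated vertex, all of whose vertices have their positions $X_j(t)$ in the doubled ball. A forest of this kind has at most $20$ components. So, for a given time and a given ball of radius $O(R_0)$, the expected number of such forests is at most
\[
C\,(NR_0^3\cdot Ns^6)^{20}\lesssim\var^2 .
\]
It suffices to consider $O(\var^{-1})$ times and balls, and the claim follows.

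Consequently only $O(R_0^{-3})=O(\var^{-3/4})$ points are discarded. By \eqref{term}, their total contribution to (c) is at most
\[
CN^{-1}r^{-3}\big(1+r^2R_0^{-3}\big)\lesssim\var^\gamma .
\]
Thus (c) and the convergence of the empirical measure persist. \qed

\begin{thebibliography}{99}
\bibitem{AC} T. Alazard, R. Carles, Semi-classical limit of Schr\"odinger--Poisson equations in space dimension $n\ge3$, J. Differential Equations 233 (2007).
\bibitem{APPP} A. Athanassoulis, T. Paul, F. Pezzotti, M. Pulvirenti, Strong semiclassical approximation of Wigner functions for the Hartree dynamics, arXiv:1009.0470.
\bibitem{APPP2} A. Athanassoulis, T. Paul, F. Pezzotti, M. Pulvirenti, Semiclassical propagation of coherent states for the Hartree equation, Ann. Henri Poincar\'e 12 (2011).
\bibitem{BEH} A. Baradat, L. Ertzbischoff, D. Han-Kwan, Multiphasic formulation of Vlasov equations and applications, arXiv:2609.12659.
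\bibitem{BD} C. Bardos, P. Degond, Global existence for the Vlasov--Poisson equation in 3 space variables with small initial data, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 2 (1985).
\bibitem{Bog} M. E. Bogovski\u{\i}, Solution of the first boundary value problem for the equation of continuity of an incompressible medium, Dokl. Akad. Nauk SSSR 248 (1979).
\bibitem{CLS} J. J. Chong, L. Lafleche, C. Saffirio, On the $L^2$ rate of convergence in the limit from the Hartree to the Vlasov--Poisson equation, J. \'Ec. polytech. Math. 10 (2023).
\bibitem{GV} J. Ginibre, G. Velo, On a class of non linear Schr\"odinger equations with non local interaction, Math. Z. 170 (1980).
\bibitem{GP1} F. Golse, T. Paul, The Schr\"odinger equation in the mean-field and semiclassical regime, Arch. Ration. Mech. Anal. 223 (2017).
\bibitem{GP2} F. Golse, T. Paul, Mean-field and classical limit for the $N$-body quantum dynamics with Coulomb interaction, Comm. Pure Appl. Math. 75 (2022).
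\bibitem{Hag} G. A. Hagedorn, Semiclassical quantum mechanics I, Comm. Math. Phys. 71 (1980).
\bibitem{HWX} F. Huang, J. Wu, H. Xiong, Sharp nonuniqueness for the three-dimensional Vlasov--Poisson system, arXiv:2612.09784.
\bibitem{LS} L. Lafleche, C. Saffirio, Strong semiclassical limits from Hartree and Hartree--Fock to Vlasov--Poisson equations, Anal. PDE 16 (2023), arXiv:2003.02926.
\bibitem{LP} D. Lazarovici, P. Pickl, A mean field limit for the Vlasov--Poisson system, Arch. Ration. Mech. Anal. 225 (2017).
\bibitem{LPa} P.-L. Lions, T. Paul, Sur les mesures de Wigner, Rev. Mat. Iberoamericana 9 (1993).
\bibitem{LPe} P.-L. Lions, B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system, Invent. Math. 105 (1991).
\bibitem{Loe} G. Loeper, Uniqueness of the solution to the Vlasov--Poisson system with bounded density, J. Math. Pures Appl. 86 (2006).
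\bibitem{MM} P. A. Markowich, N. J. Mauser, The classical limit of a self-consistent quantum-Vlasov equation in 3D, Math. Models Methods Appl. Sci. 3 (1993).
\bibitem{Pf} K. Pfaffelmoser, Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data, J. Differential Equations 95 (1992).
\bibitem{Ser} S. Serfaty, Mean field limit for Coulomb-type flows, with an appendix with M. Duerinckx, Duke Math. J. 169 (2020).
\bibitem{Smi} M. Smith, The semiclassical limit from Hartree to Vlasov at positive density: strong uniform-in-time convergence and scattering, arXiv:2607.22490.
\bibitem{Z} P. Zhang, Wigner measure and the semiclassical limit of Schr\"odinger--Poisson equations, SIAM J. Math. Anal. 34 (2002).
\bibitem{ZZM} P. Zhang, Y. Zheng, N. J. Mauser, The limit from the Schr\"odinger--Poisson to the Vlasov--Poisson equations with general data in one dimension, Comm. Pure Appl. Math. 55 (2002).
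\end{thebibliography}

\end{document}
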